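\documentclass[10pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{prop}{Proposition}
\newtheorem{cor}{Corollary}
\newtheorem{definition}{Definition}
\newtheorem{rem}{Remark}
\numberwithin{equation}{section}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\curl}{curl}
\newcommand{\eps}{\varepsilon}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathsf C}
\newcommand{\dd}{\,{\rm d}}
\begin{document}
\title{Well-posedness of the Euler equations through the formation of a cusp.\\ Application to the rebound of a rigid body in a perfect fluid.}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
A rigid solid in a two dimensional perfect fluid can hit the wall of the cavity with nonzero velocity, and the known well-posedness theorems stop at that instant. We continue the motion beyond it, for arbitrary bounded vorticity and with no symmetry or smallness assumption. For every restitution coefficient $e\in[0,1]$, exactly one solution conserves the circulation, obeys Newton's impact law, and slides along the wall once it has stopped bouncing. It is global whenever the solid can only touch the wall at a single nondegenerate point. We then examine these three rules. Without the first, every rebound has a continuum of continuations with the same energy. The first two, with $e=1$, arise in the limit of short range repulsive forces. The third is enforced by the fluid itself, unless an explicit circulation defect vanishes. The proofs rely on an area preserving change of variables which opens the contact point into a segment.
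\end{abstract}

\section{Introduction: setting, contact laws and main results}

This paper is about what happens after a rigid solid, moving freely in a perfect fluid, has hit the wall of the cavity. Munnier and Ramdani \cite{MR} showed that such a collision can occur in finite time and with nonzero velocity. The fluid domain, an annulus until then, is pinched into a domain with two cusps, and the fluid velocity becomes unbounded. Our purpose is to decide whether the motion can be continued and what determines the continuation.

Let the cavity $\C\subset\R^2$ and the interior of the solid be bounded, simply connected domains with $C^\infty$ boundaries. A position $q\in\R^2\times(\R/2\pi\mathbb Z)$ consists of the center of mass $\xi_G$ and the orientation of the solid. We write $S(q)\subset\overline\C$ for the closed set occupied by the solid, and
$$\Gamma(q):=\partial S(q),\qquad \Omega(q):=\C\setminus S(q),\qquad \eps(q):={\rm dist}(S(q),\partial\C).$$
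A contact is \emph{simple} if $\Gamma(q)$ meets $\partial\C$ at a single point, and the width of the gap at distance $x$ from this point is equivalent to $\kappa x^2$ with $\kappa>0$. Let $\mathcal Q$ be the set of positions with either no contact or a simple contact. The function $\eps$ is smooth near simple contacts. Our results are global in time under the assumption
\begin{itemize}
\item[(H)] every contact position is simple.
\end{itemize}
By Blaschke's rolling theorem, (H) holds if $\C$ satisfies the interior disk condition with some radius $R$ and the curvature of the solid exceeds $1/R$. It thus holds in any smooth cavity for a solid of positive curvature which has been scaled down enough.

\subsection{The fluid-structure problem and its contact laws}

The fluid has density $1$, and $M$ is the inertia matrix of the solid. A vector $v\in\R^3$ defines a rigid velocity field $v_S$ on $S(q)$. In the absence of contact, the equations are
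\begin{equation}\label{euler}
\begin{gathered}
\partial_tu+u\cdot\nabla u+\nabla P=0,\quad \dv u=0\quad\text{in }\Omega(q),\\
u\cdot n=0\ \text{ on }\partial\C,\qquad u\cdot n=v_S\cdot n\ \text{ on }\Gamma(q),\\
q'=v,\qquad Mv'=\int_{\Gamma(q)}P\,\big(n,(\xi-\xi_G)^\perp\cdot n\big),
\end{gathered}
\end{equation}
where $n$ points out of the fluid and $\xi^\perp=(-\xi_2,\xi_1)$. A velocity $(v,u)\in\R^3\times L^2(\Omega(q))$ is \emph{admissible} if the field equal to $u$ in $\Omega(q)$, to $v_S$ in $S(q)$ and to $0$ outside $\C$ is divergence free in $\R^2$. Its energy is $E:=\frac12Mv\cdot v+\frac12\int|u|^2$ and its vorticity is $\omega:=\curl u$ in $\Omega(q)$. To compare velocities at different positions, we extend $u$ by zero to $\C$. The following form of \eqref{euler}, which is d'Alembert's principle, still makes sense during contact.

\begin{definition}\label{def}
A weak solution on $[0,T[$ consists of a locally Lipschitz path $q(t)\in\mathcal Q$ and of admissible velocities $(v(t),u(t))$, with $q'=v$ almost everywhere, such that:
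\begin{enumerate}
\item $(v,u)$ is right continuous with left limits in $\R^3\times L^2(\C)$, and is continuous at times without contact;
\item $\|\omega(t)\|_{L^\infty}$ is locally bounded;
\item we have
\begin{equation}\label{weak}
\int_0^T\Big(Mv\cdot\eta'+\int_{\Omega(q)}u\cdot(\partial_tw+u\cdot\nabla w)\dd\xi\Big)\dd t=0
\end{equation}
for all $(\eta,w)$, admissible at each time and vanishing for $t$ outside a compact subset of $]0,T[$, with $\eta$ Lipschitz, $w$ continuous up to the boundary, $\nabla w\in L^\infty$ and $\partial_tw\in L^2$.
\end{enumerate}
\end{definition}

At a contact, the continuity of $w$ forces $\eta_S$ to be tangent to the wall. Hence \eqref{weak} says that the wall exerts no friction, but it leaves the normal reaction undetermined.

A \emph{flight} is a maximal time interval without contact. A contact time $t$ is a \emph{real shock} if $\eps'(t^-)<0$, and a \emph{resting contact} if $\eps'(t^+)=0$. Given $e\in[0,1]$, we consider three laws.
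\begin{itemize}
\item[(K)] \emph{Kelvin's law.} The counterclockwise circulation $\oint_{\Gamma}u\cdot{\rm d}\xi$ has the same value $\gamma$ at all times without contact.
\item[(N)] \emph{Newton's law.} At every contact time, $\eps'(t^+)=-e\,\eps'(t^-)$.
\item[(A)] \emph{Adhesion.} After a resting contact the solid remains in contact with the wall, along which it is free to slide and roll.
\end{itemize}

Glass and Sueur \cite{GS} extended Yudovich's theorem \cite{Yu} to System~\eqref{euler}: for bounded vorticity, a unique solution exists until the first collision. The reduction of Newton's equations to an ordinary differential equation in \cite{GLMS} has the same limitation. Collisions in potential flow were found by Houot and Munnier \cite{HM} for a disk, and in \cite{MR} for symmetric solids with a power law profile. Coutand \cite{Co} obtained them for symmetric solids falling under gravity with small odd vorticity. These works end at the time of contact. For viscous fluids, weak solutions exist regardless of contacts \cite{SST}, but they need not be unique after a contact \cite{St}. We know of no earlier uniqueness theorem past a collision in a perfect fluid.

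\subsection{Main results: the Cauchy problem through the cusp}

We say that a sequence of motions \emph{converges} on an interval if the positions converge locally uniformly, and the velocities converge in $\R^3\times L^2(\C)$ at each time at which the limit has no contact.

\begin{theorem}\label{main}
Let $e\in[0,1]$, let $q_0$ be a position without contact, and let $(v_0,u_0)$ be an admissible velocity with bounded vorticity $\omega_0$. There is exactly one maximal weak solution with these data which satisfies {\rm(K)}, {\rm(N)} and {\rm(A)}. If its lifespan $T$ is finite, then $q(t)$ tends to a contact position which is not simple. In particular, under {\rm(H)}, the solution is global.

Let $T_r$ be the time of the first resting contact, with $T_r:=T$ if there is none. Then:
\begin{enumerate}
\item The contact times in $[0,T_r[$ are isolated real shocks.
\item $\|\omega(t)\|_{L^\infty}\leqslant\|\omega_0\|_{L^\infty}$. The energy changes only at real shocks, where it drops by $\frac12\mu(1-e^2)\eps'(t^-)^2$. Here $\mu=\mu(q)>0$ is the effective mass defined in Section~\ref{sec:frame}.
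\item If a sequence of initial positions and velocities converges to these data, with uniformly bounded vorticities, then the corresponding solutions converge on $[0,T_r[$.
\end{enumerate}
\end{theorem}

Some rule such as (A) is needed even without fluid: a particle bouncing elastically under a smooth force can have several motions issued from a resting contact \cite{Sch,Ba}. Here, however, the fluid imposes (A) unless one more scalar quantity vanishes. At a resting contact, $u$ turns out to be bounded, and we define the \emph{circulation defect}
$$a:=\gamma-\oint_{\Gamma}u\cdot{\rm d}\xi .$$
It is the part of the circulation which has concentrated at the contact point. Near such a state, a solid which is off the wall feels an unbounded suction:
\begin{equation}\label{suction}
\mu\,\eps''\sim-\frac{a^2\sqrt\kappa}{4\pi\sqrt\eps}.
\end{equation}

\begin{theorem}\label{adh}
Let a weak solution satisfying {\rm(K)} and {\rm(N)} have a resting contact at $t_0>0$, with $a(t_0)\neq0$. Then the solid stays in contact on some interval $[t_0,t_0+\delta]$. If $e=1$, it was already in contact on some interval $[t_0-\delta,t_0]$.

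Consequently, {\rm(K)} and {\rm(N)} alone determine the solution as long as no resting contact with $a=0$ occurs. For $e=1$, a first resting contact necessarily has $a=0$.
\end{theorem}

Unlike (A), the law (K) is independent of the equations of motion. It can be derived, together with (N) for $e=1$, by replacing the wall reaction with a repulsive force, as is common in computations \cite{GPHJ}. Let $G\in C^\infty(]0,+\infty[)$ vanish on $[1,+\infty[$, with $G'<0$ on $]0,1[$ and $G(0^+)=+\infty$.

\begin{theorem}\label{select}
Consider the solution of Theorem~\ref{main}.
\begin{enumerate}
\item Let $t_1<T_r$ be a real shock. For every $\gamma_+\in\R$, the solution on $[0,t_1[$ has exactly one short time continuation as a weak solution which satisfies {\rm(N)} and has circulation $\gamma_+$ after $t_1$. All these continuations have the same energy.
\item Assume {\rm(H)} and $e=1$. For small $\delta>0$, add the force $-\nabla_q\big(G(\eps(q)/\delta)\big)$ to the last equation of \eqref{euler}. The resulting system has a unique global solution with the same data, and this solution has no contact. As $\delta\to0^+$, it converges on $[0,T_r[$ to the solution of Theorem~\ref{main}, whatever the profile $G$.
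\end{enumerate}
\end{theorem}

The first assertion is related to Lighthill's observation \cite{Li} that bodies which separate in a perfect fluid can carry circulation away with them.

\begin{cor}\label{cor}
Assume {\rm(H)} and $e=1$. Then $T_r=+\infty$ in each of the following cases:
\begin{enumerate}
\item $|\gamma|>C_0(\sqrt E+\|\omega_0\|_{L^\infty})$, where $C_0$ depends only on the cavity and the solid (this is a nonempty open set of data);
\item $\omega_0$ is a given constant, for instance $0$, $\gamma$ is given, and $(q_0,v_0)$ lies outside a set of measure zero.
\end{enumerate}
In these cases {\rm(A)} plays no role, every bounded time interval contains finitely many collisions, and the convergence in Theorem~\ref{select} holds for all time.
\end{cor}

We do not continue the motion past multiple or degenerate contacts, such as the smooth landings of \cite{MR}. At resting contacts with $a=0$, the law (A) remains a modeling choice.

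Proving uniqueness after a rebound at $t=0$ raises two difficulties.
\begin{enumerate}
\item In the gap, $\nabla u$ is of size $1/t$, with a constant which grows with the circulation. Yudovich's energy argument does not close.
\item Two solutions live in different domains, both of which degenerate as $t\to0$.
\end{enumerate}
As in \cite{MR}, we straighten the gap. But our abscissa is the \emph{area} of fluid counted from the neck. All fluid domains then become the same cylinder, and the squeezing flow, which is responsible for the rate $1/t$, disappears from the transport equation. We compare particle trajectories, in the spirit of \cite{MP,Lo}, in a metric attached to each particle. One singular term remains. It comes from the growth of the metric, and its coefficient is exactly the borderline $1/t$ allowed by Nagumo's criterion \cite{Na}. For the Euler equations in fixed singular domains, we refer to \cite{LMW,KZ,AN}.

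\subsection{Outline}
Section~\ref{sec:change} describes the change of variables. In Section~\ref{sec:frame} we set up the elliptic problem on the cylinder and rewrite the equations there. Local uniqueness, existence and stability are proved in Section~\ref{sec:local}. Theorems~\ref{main} and~\ref{adh} are proved in Section~\ref{sec:appl}, and Theorem~\ref{select} and Corollary~\ref{cor} in Section~\ref{sec:back}. The appendices contain the construction of the change of variables and the technical estimates.

\section{From the physical domain to a fixed cylinder}\label{sec:change}

We work in a small neighborhood of a position $q_*\in\mathcal Q$, called a chart. Suppose first that $q_*$ is a contact position. We use coordinates $q=(\eps,\theta)$, where $\eps\geqslant0$ and $\theta$ ranges over a disk of $\R^2$, and we denote the coordinate vectors by $e_j$. Let $A$ be the area of the fluid and set
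$$\Sigma:=(\R/A\mathbb Z)\times\,]0,1[,\qquad \sigma=(s,y)\in\Sigma,\quad |s|\leqslant A/2.$$
The constants in $\lesssim$, $\asymp$ and $O(\cdot)$ are uniform in the chart, down to $\eps=0$. We shall use a weight $r(q,s)$, whose square is the local width of the gap, such that
\begin{equation}\label{weight}
r\asymp\sqrt\eps+|s|^{1/3},\qquad\text{hence}\qquad
\int_\Sigma r^{-k}\dd\sigma\asymp
\begin{cases}1&\text{if }k<3,\\ \eps^{(3-k)/2}&\text{if }k>3.\end{cases}
\end{equation}
A function $f(q,\sigma)$, smooth where $r>0$, \emph{has order $k$} if
$$|\partial_\eps^i\partial_s^j\partial_{\theta,y}^\alpha f|\lesssim r^{k-2i-3j}\qquad\text{for all }i,j,\alpha.$$

\begin{lemma}\label{lem:chart}
There are a weight $r$ satisfying \eqref{weight} and maps $\Theta=\Theta_q$ from $\overline\Sigma$ onto $\overline{\Omega(q)}$, smooth in $(q,\sigma)$ where $r>0$, with the following properties. On $\{r>0\}$, $\Theta_q$ is a diffeomorphism with Jacobian $1$. It sends $\{y=0\}$ to the wall and $\{y=1\}$ to $\Gamma(q)$. For $\eps=0$ it sends $\{s=0\}$ to the contact point. Moreover:
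\begin{enumerate}
\item $\partial_s\Theta$, $\partial_y\Theta$, $\partial_\theta\Theta$ and $\partial_\eps\Theta$ have orders $-2$, $2$, $0$ and $-1$.
\item Let $w_j:=\partial_{q_j}\Theta\circ\Theta^{-1}$. Then $(e_j,w_j)$ is admissible, $w_\theta$ is continuous in $(q,\xi)$ up to the contact point, and
$$\nabla w_\theta=O(1),\qquad\partial_qw_\theta=O(1/r),\qquad\curl w_\eps=O(1/r).$$
\item Let $\Delta$ be the Laplacian in the physical variable. Then $\Delta y$ has order $-2$. For $k=3,4$, we have $-\Delta\big(y(1-y)r^k\big)\asymp r^{k-4}$ where $r$ is small.
\item For $\eps>0$, $\int_\Sigma\partial_q\Theta\cdot\partial_s\Theta\dd\sigma=O(1)$. The integral $I(q):=\int_\Sigma|\partial_s\Theta|^2\dd\sigma$ satisfies
$$\eps^{1/2}I\to\pi/\sqrt\kappa,\qquad \eps^{3/2}\partial_\eps I\to-\pi/(2\sqrt\kappa)$$
as $\eps\to0^+$, uniformly in $\theta$, where $\kappa=\kappa(\theta)$.
\end{enumerate}
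\end{lemma}

The proof is given in Appendix~\ref{app:chart}. If $q_*$ has no contact, the same construction gives a smooth family of area preserving diffeomorphisms. In such a chart we set $r=1$ and treat all three coordinates like $\theta$. The estimates below then hold with $\eps$ replaced by $1$.

\section{Functional framework}\label{sec:frame}

\subsection{The elliptic problem}
For $Z=(v,\Psi)$, where $v=(v_\eps,v_\theta)\in\R^3$ and $\Psi$ is a function on $\Sigma$, we set
\begin{gather*}
U_q(Z):=v\cdot\partial_q\Theta-\partial_y\Psi\,\partial_s\Theta+\partial_s\Psi\,\partial_y\Theta,\\
|Z|_*:=|v_\theta|+r^{-1}|v_\eps|+r^2|\partial_s\Psi|+r^{-2}|\partial_y\Psi|,\qquad
\|Z\|:=\big\||Z|_*\big\|_{L^2(\Sigma)}.
\end{gather*}
We write $|\Psi|_*$ and $\|\Psi\|$ when $v=0$. Let $\mathcal H_q$ be the space of all $Z$ with $\|Z\|<\infty$ such that $\Psi$ vanishes on $\{y=0\}$ and equals a constant $c(\Psi)$ on $\{y=1\}$. Since $\Theta$ preserves area,
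$$U_q(Z)=u\circ\Theta\qquad\text{with}\qquad u=\textstyle\sum_jv_jw_j+\nabla^\perp(\Psi\circ\Theta^{-1}).$$
The map $Z\mapsto(v,u)$ identifies $\mathcal H_q$ with the space of admissible velocities. Integration in $y$ and \eqref{weight} give
\begin{equation}\label{hardy}
\|r^{-2}\Psi\|_{L^2}\leqslant\|\Psi\|,\qquad |c(\Psi)|\lesssim\eps^{1/4}\|\Psi\|.
\end{equation}
At a contact, therefore, $c(\Psi)=0$. Moreover, smooth functions with compact support in $\Sigma\setminus\{s=0\}$ are then dense. Indeed, a cut-off $\chi$ at $r\asymp\delta$ has $|\chi|_*\lesssim1/r$, so the first inequality controls the error.

Twice the energy is the quadratic form of
$$B_q(Z,W):=Mv\cdot\eta+\int_\Sigma U_q(Z)\cdot U_q(W)\dd\sigma,\qquad W=(\eta,\Phi),$$
where $M$ is now written in the chart. The matrix $(r^2\partial_s\Theta,r^{-2}\partial_y\Theta)$ is bounded and has determinant $1$. Hence Lemma~\ref{lem:chart} yields
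\begin{equation}\label{B}
B_q(Z,Z)\asymp\|Z\|^2,\qquad
|\partial_\eps^i\partial_\theta^\alpha B_q(Z,W)|\lesssim\int_\Sigma r^{-2i}|Z|_*|W|_*\dd\sigma.
\end{equation}

Consider an admissible velocity with bounded vorticity, and with circulation $\gamma$ if $\eps>0$. Set $\varpi:=\omega\circ\Theta$ and $p_j:=B_q(Z,(e_j,0))$. By Green's formula,
\begin{equation}\label{var}
B_q(Z,W)=p\cdot\eta-\int_\Sigma\varpi\Phi\dd\sigma-\gamma\,c(\Phi)\qquad\forall\,W=(\eta,\Phi)\in\mathcal H_q.
\end{equation}
Conversely, \eqref{var} determines $Z$ from $\gamma$ and the \emph{state} $(q,p,\varpi)$. At a contact, $Z$ does not depend on $\gamma$. From now on $|p|+\|\varpi\|_{L^\infty}+|\gamma|$ stays below a fixed bound, on which constants may depend. The vorticities carry the weak-$*$ topology, which is then compact and metrizable.

Set $|\sigma|_h^2:=h^{-2}s^2+h^2y^2$ for $h>0$. The function $\lambda(d):=d\ln(2+1/d)$ is increasing and concave.

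\begin{lemma}\label{lem:ell}
Let $Z=(v,\Psi)$ solve \eqref{var}, and let $c=c(\Psi)$. Put $K:=1$ if $\eps=v_\eps=0$, and $K:=1/r$ otherwise.
\begin{enumerate}
\item We have $|v|\lesssim1$ and
\begin{equation}\label{point}
|c|\lesssim\sqrt\eps,\qquad|\partial_s\Psi|\lesssim K,\qquad|\partial_y\Psi-c|\lesssim r^4K,\qquad |Z|_*\lesssim K.
\end{equation}
\item If $r^2\asymp h$ on the segment $[\sigma,\tilde\sigma]$, then
\begin{equation}\label{LL}
|\nabla^\perp\Psi(\sigma)-\nabla^\perp\Psi(\tilde\sigma)|_h\lesssim K\lambda(|\sigma-\tilde\sigma|_h).
\end{equation}
\item The velocity $(v,u)\in\R^3\times L^2(\C)$ depends continuously on $(q,p,\varpi,\gamma)$, up to $\eps=0$. So does $\nabla\Psi$, locally uniformly where $r>0$.
\end{enumerate}
\end{lemma}

The proof is given in Appendix~\ref{app:tech}.

We now separate the normal motion from the rest. Let $Z^1=(v^1,\Psi^1)$ minimize $B_q(W,W)$ under the constraint $\eta_\eps=1$, and let $\mu(q)\asymp1$ be the minimum. Then $B_q(Z^1,W)=\mu\eta_\eps$. Thus $Z^1/\mu$ solves \eqref{var} with $p=(1,0,0)$, $\varpi=0$ and $\gamma=0$. Write
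\begin{equation}\label{split}
Z=Z^0+v_\eps Z^1,\qquad E=E^0+\tfrac12\mu v_\eps^2,\qquad E^0:=\tfrac12B_q(Z^0,Z^0).
\end{equation}
Then $Z^0=(v^0,\Psi^0)$ solves \eqref{var} restricted to the subspace $\{\eta_\eps=0\}$, so it does not depend on $p_\eps$. It also solves \eqref{var} itself with $p_\eps$ replaced by $p_\eps-\mu v_\eps$. Lemma~\ref{lem:ell} therefore applies to $Z^0$ and $Z^1$. In particular, $\mu$ and $E^0$ are continuous functions of $(q,p_\theta,\varpi,\gamma)$, up to $\eps=0$.

\subsection{The equations of motion on the cylinder}

\begin{prop}\label{prop:red}
Let a motion satisfy all the conditions of Definition~\ref{def} except possibly \eqref{weak}, and remain in one chart. If \eqref{weak} holds, then the circulation is constant on each flight and, in the sense of distributions,
\begin{subequations}\label{red}
\begin{alignat}{2}
\partial_t\varpi+\dv(\varpi\nabla^\perp\Psi)&=0&\quad&\text{where }r>0,\label{red1}\\
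q'=v,\qquad p_\theta'&=\tfrac12\partial_\theta B_q(Z,Z)&&\text{on the whole time interval},\label{red2}\\
p_\eps'&=\tfrac12\partial_\eps B_q(Z,Z)&&\text{on the flights}.\label{red3}
\end{alignat}
\end{subequations}
The converse holds if the contact times form a countable set, apart from at most one interval.
\end{prop}

\begin{proof}
On $\Sigma$, the material derivative $D_t=\partial_t+u\cdot\nabla$ becomes $\partial_t+\nabla^\perp\Psi\cdot\nabla$. Hence $(D_tw_j)\circ\Theta=\partial_{q_j}U_q(Z)$. For the test pair $\chi(t)(e_j,w_j)$, identity \eqref{weak} therefore reads
$$\int\big(\chi'p_j+\tfrac12\chi\,\partial_{q_j}B_q(Z,Z)\big)\dd t=0.$$
By Lemma~\ref{lem:chart}, this pair is allowed at all times for the $\theta$ directions, and on flights for the $\eps$ direction. This gives \eqref{red2} and \eqref{red3}.

Next take a test pair $(0,\nabla^\perp\varphi)$ which vanishes near the contact points, with $\varphi=0$ on the wall and $\varphi=c_\varphi(t)$ on $\Gamma$. On its support $u$ is $W^{1,k}$ for all finite $k$, and $\dv u=0$ gives
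$$u\cdot D_t\nabla^\perp\varphi=u\cdot\nabla^\perp D_t\varphi-\tfrac12\nabla^\perp|u|^2\cdot\nabla\varphi.$$
The last term has zero integral, and $D_t\varphi$ equals $0$ on the wall and $c_\varphi'$ on $\Gamma$. So \eqref{weak} reads
$$\int\Big(\int\omega D_t\varphi\dd\xi+\gamma(t)c_\varphi'\Big)\dd t=0.$$
Compactly supported $\varphi$ give \eqref{red1}. Since $\nabla^\perp\Psi$ is continuous and tangent on $\{y=0,1\}$, the test functions in \eqref{red1} need not vanish there. What remains of the identity is $\gamma'=0$ on flights.

For the converse, write a test pair as $\sum\eta_j(e_j,w_j)+(0,\nabla^\perp\varphi)$. On flights, the computations above can be read backwards. On an interval of contact we have $\eta_\eps=0$. Moreover $\varphi=O(r^4)$ and $\nabla\varphi=O(r^2)$, because $\varphi$ vanishes on both sides of the gap and has bounded second derivatives. Also $r^{-2}\partial_t\varphi\in L^2$, as in \eqref{hardy}. We can thus cut $\varphi$ off near the contact point with an error tending to zero, and argue as before.

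Finally, $p_\theta$ and $\varpi$ have no jumps, by \eqref{red}. So a jump of $Z$ at a contact is a multiple of $Z^1$, which is orthogonal to the test pair since $\eta_\eps=0$ there. The function $Mv\cdot\eta+\int u\cdot w$ is therefore continuous in time. Outside a closed countable set, it is locally absolutely continuous, and its derivative is the integrable function appearing in \eqref{weak}. This proves \eqref{weak}.
\end{proof}

On a flight, or on an interval of contact, density gives
\begin{equation}\label{dual}
\frac{\rm d}{{\rm d}t}\int_\Sigma\varpi\Phi=\int_\Sigma\varpi\,\nabla^\perp\Psi\cdot\nabla\Phi,\qquad\text{with}\quad|\nabla^\perp\Psi\cdot\nabla\Phi|\leqslant|\Psi|_*|\Phi|_*.
\end{equation}
Here $\Phi\in H^1(\Sigma)$ in the first case, and $(0,\Phi)\in\mathcal H_q$ in the second. The right hand side of \eqref{var} is thus locally Lipschitz in time for the dual norm, provided we restrict to $\eta_\eps=0$ in the second case. Hence $Z$ is locally Lipschitz and, for such $W$,
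\begin{equation}\label{Zprime}
B_q(Z',W)=\tfrac12\eta\cdot\partial_qB_q(Z,Z)-v\cdot\partial_qB_q(Z,W)-\int_\Sigma\varpi\,\nabla^\perp\Psi\cdot\nabla\Phi .
\end{equation}
The choice $W=Z$ shows that \emph{the energy is constant on flights and on intervals of contact}.

\section{Local well-posedness and convergence results}\label{sec:local}

Fix $\gamma$. We call a state \emph{free} if there is no contact, \emph{outgoing} if $\eps=0<v_\eps$, and \emph{resting} if $\eps=v_\eps=0$. A \emph{local solution} issued from such a state at $t=0$ is a continuous path of states solving \eqref{red} for small $t$. We require $\eps(t)>0$ for $t>0$ in the first two cases, and $\eps\equiv0$ in the third. In the third case $Z=Z^0$, and $p_\eps$ is not an unknown.

\begin{prop}\label{prop:uniq}
Two local solutions issued from the same free, outgoing or resting state coincide for small times.
\end{prop}

\begin{proof}
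We mark the second solution with a tilde and write $[f]:=f-\tilde f$. We begin with the outgoing case, in which $\eps(t)\asymp\tilde\eps(t)\asymp t$. The weights $r$ at all positions between $q(t)$ and $\tilde q(t)$ are then comparable.

\medskip\noindent{\bf Step 1} (Trajectories).
The field $\nabla^\perp\Psi$ is log-Lipschitz, locally uniformly outside $\{t=s=0\}$. Each $\sigma_0=(s_0,y_0)$ with $s_0\neq0$ has therefore a unique trajectory $X(t,\sigma_0)=(s(t),y(t))$. The map $X(t,\cdot)$ is injective and locally preserves area, so it preserves the finite measure of $\Sigma$. Uniqueness for transport by log-Lipschitz fields gives $\varpi(t,X(t,\sigma_0))=\varpi(0,\sigma_0)$.

By \eqref{point}, $|s'|\lesssim\sqrt t+|s|$. Thus
\begin{equation}\label{stay}
|s(t)-s_0|\lesssim t^{3/2}+t|s_0|,
\end{equation}
where $s(t)$ is lifted to $\R$. For small $t$, on the whole segment joining $X(t,\sigma_0)$ to $\tilde X(t,\sigma_0)$, it follows that
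$$r^2\asymp h(t,\sigma_0):=t+|s_0|^{2/3}.$$
We measure the distance between the two solutions by
$$\rho(t)^2:=\int_\Sigma\big|[X](t,\sigma_0)\big|^2_{h(t,\sigma_0)}\dd\sigma_0,\qquad m(t):=\sup_{0<t'\leqslant t}\|[Z](t')\|.$$

\noindent{\bf Step 2} (Vorticity). We claim that
\begin{equation}\label{haj}
\Big|\int_\Sigma[\varpi]\Phi\dd\sigma\Big|\lesssim\rho\,\|\Phi\|.
\end{equation}
We use the pointwise inequality for Sobolev functions, see \cite{Ha}. If $\mathcal R$ is a rectangle and $\Phi\in H^1(\mathcal R)$, there is $g$ with $\|g\|_{L^2(\mathcal R)}\leqslant C\|\nabla\Phi\|_{L^2(\mathcal R)}$ and
$$|\Phi(b)-\Phi(\tilde b)|\leqslant|b-\tilde b|\,(g(b)+g(\tilde b))$$
for $b,\tilde b$ outside a null set. The constant does not depend on $\mathcal R$: extend $\Phi$ periodically by reflections, and take for $g$ a multiple of the maximal function of $|\nabla\Phi|$.

Consider the labels with $2^{-k}\leqslant h<2^{1-k}$. By \eqref{stay}, the points $X$ and $\tilde X$ lie together in one of at most two rectangles on which $r^2\asymp2^{-k}$. As $k$ varies, these rectangles have bounded overlap. On each of them we apply the inequality in the variables $(2^ks,2^{-k}y)$. These variables preserve area, their Euclidean norm is comparable to $|\cdot|_h$, and the norm of the gradient of $\Phi$ is comparable to $|\Phi|_*$. Summing the functions $g$, we get
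$$|\Phi(X)-\Phi(\tilde X)|\lesssim|[X]|_h\,(g(X)+g(\tilde X)),\qquad\|g\|_{L^2(\Sigma)}\lesssim\|\Phi\|.$$
Since $\int[\varpi]\Phi=\int\varpi(0,\cdot)(\Phi(X)-\Phi(\tilde X))$, this proves \eqref{haj}.

\medskip\noindent{\bf Step 3} (Velocities).
Subtract the two identities \eqref{var} and take $W=[Z]$. We use \eqref{B}, the bound $|\tilde Z|_*\lesssim1/r$, and $\|r^{-3}\|_{L^2}\lesssim t^{-3/4}$. This gives
$$\|[Z]\|\lesssim|[p]|+\rho+t^{-3/4}|[q]|.$$
The same bounds, applied to \eqref{red2} and \eqref{red3}, give
$$|[p]'|\lesssim t^{-3/4}\|[Z]\|+t^{-3/2}|[q]|.$$
Now $|[q]|\lesssim t\,m$, and hence $|[p]|\lesssim t^{1/4}m$. For small $t$ we can absorb these terms, and we obtain
\begin{equation}\label{mrho}
m(t)\lesssim\sup_{t'\leqslant t}\rho(t').
\end{equation}

\noindent{\bf Step 4} (Conclusion).
Since $\partial_th=1\leqslant h/t$, the variation of the metric contributes at most $\frac2t|[X]|_h^2$ to the derivative of $|[X]|_h^2$. Furthermore,
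$$[X]'=\big(\nabla^\perp\Psi(X)-\nabla^\perp\Psi(\tilde X)\big)+\nabla^\perp[\Psi](\tilde X).$$
To the first term we apply \eqref{LL}, with $K\lesssim t^{-1/2}$. The $|\cdot|_h$ norm of the second is comparable to $|[\Psi]|_*(\tilde X)$. As $d\lambda(d)\lesssim\lambda(d^2)$, Jensen's inequality yields
\begin{equation}\label{nagumo}
(\rho^2)'\leqslant\frac2t\rho^2+Ct^{-1/2}\lambda(\rho^2)+C\rho\,m.
\end{equation}

We have $\rho(t)=o(t)$. Indeed, for $s_0\neq0$ the two trajectories have the same initial velocity, by Lemma~\ref{lem:ell}, so $|[X]|_h/t\to0$. On the other hand, $|[s]|\lesssim t(\sqrt t+|s_0|)$ by \eqref{stay}, and $|[y]|\lesssim t|s_0|^{-1/3}$ by \eqref{point}. Thus $|[X]|_h/t\lesssim|s_0|^{-1/3}\in L^2(\Sigma)$, and dominated convergence applies.

Let $\Lambda(t):=\sup_{t'\leqslant t}\rho(t')^2/t'^2$, so that $\Lambda(0^+)=0$. When we differentiate $\rho^2/t^2$, the first term on the right of \eqref{nagumo} cancels. With \eqref{mrho} and $t^{-2}\lambda(t^2\Lambda)\lesssim|\ln t|\lambda(\Lambda)$, we find
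$$\Lambda(t)\lesssim\int_0^tt'^{-1/2}\,|\ln t'|\,\lambda(\Lambda(t'))\dd t'.$$
Osgood's lemma gives $\Lambda=0$. Then $m=0$ and the solutions coincide.

\medskip\noindent{\bf Step 5} (The other cases).
In the resting case we have $K=1$, $c=0$ and $|s'|\lesssim|s|$. Trajectories do not reach $\{s=0\}$, and Steps 1 and 2 hold with $h:=|s_0|^{2/3}$. In Step 3 we use \eqref{var} on $\{\eta_\eps=0\}$. Only $\theta$ derivatives of $B_q$ occur, so the negative powers of $t$ are absent and \eqref{mrho} still holds. The metric is constant in time, so $(\rho^2)'\lesssim\lambda(\rho^2)+\rho m$, and Osgood's lemma concludes. The free case is the same with $h:=1$.
\end{proof}

\begin{prop}\label{prop:exist}
Every free, outgoing or resting state issues a local solution. Suppose that a sequence of states converges to a free or outgoing state and that the circulations converge. Then the local solutions eventually exist on a common time interval, on which their states converge uniformly.
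\end{prop}

\begin{proof}
We use Tonelli's delay method. Consider an outgoing state $((0,\theta_0),p_0,\varpi_0)$ with $v_\eps=V>0$. By Lemma~\ref{lem:ell}, it has a neighborhood $\mathcal U$ on which $v_\eps\geqslant V/2$. For small $\delta>0$, let the state be $((\delta,\theta_0),p_0,\varpi_0)$ for $t\leqslant0$. For $t>0$, solve \eqref{red} with $v$, $\Psi$ and $\partial_qB_q(Z,Z)$ computed from the state at time $t-\delta$. This is done step by step, and $\varpi$ is transported by a measure preserving flow.

As long as the state is in $\mathcal U$, we have $\eps(t)\geqslant\delta+Vt/2$, and so $\eps(t-\delta)\gtrsim t$. Then \eqref{B} and \eqref{point} give
\begin{equation}\label{equi}
|q'|+|p_\theta'|\lesssim1,\qquad\Big|\frac{\rm d}{{\rm d}t}\int_\Sigma\varpi\Phi\Big|\lesssim\|\nabla\Phi\|_{L^\infty},
\end{equation}
as well as $|p_\eps'|\lesssim t^{-1/2}$. The paths are equicontinuous, so they stay in $\mathcal U$ for a time independent of $\delta$. A subsequence converges uniformly by Ascoli's theorem. Lemma~\ref{lem:ell} and dominated convergence show that the limit solves \eqref{red}, with $\eps(t)\geqslant Vt/2$.

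For free and resting states, the same scheme works without shifting the initial position. In the resting case we use $Z^0$ and omit \eqref{red3}.

The same bounds hold for the exact solutions issued from nearby states. Their limit points are local solutions, and Proposition~\ref{prop:uniq} identifies them.
\end{proof}

\section{Application to the collision problem}\label{sec:appl}

\subsection{Bouncing and sliding}

\begin{proof}[Proof of Theorem~\ref{main}]
We construct the solution by chaining local solutions with the initial circulation $\gamma$. By Proposition~\ref{prop:red}, they do not depend on the chart. Along the construction, $E$ and $\|\omega\|_{L^\infty}$ will not increase. Hence $q$ is Lipschitz, $p$ is bounded, and \eqref{equi} holds uniformly in each chart.

Suppose that the solution has been built on $[0,t_1[$, with $t_1$ finite. If $q(t_1^-)\notin\mathcal Q$, we set $T=t_1$. Otherwise we take a chart at $q(t_1^-)$. By \eqref{equi}, $(q,p_\theta,\varpi)$ has a limit at $t_1$. If there is no contact at $t_1$, or if the solid was already sliding, the state converges and Proposition~\ref{prop:exist} extends the solution.

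In the remaining cases we use \eqref{split}. The energy is monotone, and $E^0$ and $\mu$ converge. Therefore $\eps'(t)^2$ has a limit $V^2$ as $t\to t_1^-$, with $V\geqslant0$.
\begin{enumerate}
\item Suppose that $t_1$ ends a flight. If $V>0$, then $\eps'$ has a constant sign near $t_1$, necessarily negative. In all cases the velocity tends to $Z^0-VZ^1$. We restart from $Z^0+eVZ^1$. This state is outgoing if $eV>0$, and a new flight begins. Otherwise it is resting, and the solid slides from then on.
\item Suppose that infinitely many flights accumulate at $t_1$. Since $\eps'$ vanishes in each of them, $V=0$. The state tends to a resting state, from which the solid slides.
\end{enumerate}
The resulting motion is a weak solution by Proposition~\ref{prop:red}. It satisfies (K), (N), (A) and assertion 1. Assertion 2 follows from \eqref{split}.

Consider another solution with the same data and the same laws, and suppose that it agrees with ours before some time $t_0$. The quantities $q$, $p_\theta$ and $\varpi$ do not jump, and (N) fixes the jump of $v_\eps$. So the states at $t_0$ agree. This common state is free, outgoing or resting, and in the last case (A) gives $\eps\equiv0$ afterwards. By Proposition~\ref{prop:uniq}, the solutions agree beyond $t_0$. This proves uniqueness.

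For assertion 3, note that the initial states and circulations converge. Proposition~\ref{prop:exist} propagates the convergence along a flight. Let this flight end with a real shock at $t_1<T_r$, with speed $V$. The energies converge, and $(q_n,p_{\theta,n},\varpi_n)$ is equicontinuous by \eqref{equi}. By \eqref{split}, on a small neighborhood of $t_1$ and for large $n$, $\eps_n'$ remains as close to $-V$ as we wish until contact. Hence the $n$-th solution has a real shock at a time tending to $t_1$, and its incoming state converges. So does its outgoing state, and Proposition~\ref{prop:exist} applies again. A compact subset of $[0,T_r[$ contains finitely many shocks, and the proof is complete.
\end{proof}

\begin{rem}
Real shocks are not exceptional. By Proposition~\ref{prop:exist} and time reversal, every state with $\eps=0$ and $v_\eps<0$ is the end of a flight. The last paragraph shows that all nearby flights also end in a real shock.
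\end{rem}

\subsection{The suction force}

\begin{lemma}\label{lem:suction}
Fix $\gamma$ and a resting state with $a\neq0$.
\begin{enumerate}
\item On flights, \eqref{suction} holds as the state tends to this resting state.
\item Consider a flight between two contacts, of duration $\tau$, all of whose states are close enough to this resting state. Let $N_0$ and $N_1$ be the values of $\mu\eps'^2$ at its beginning and at its end. Then
$$\tau\asymp N_0^{3/2},\qquad|N_1-N_0|\lesssim\tau N_0.$$
\end{enumerate}
\end{lemma}

\begin{proof}
Since $\mu$ is a minimum, $\partial_q\mu=\partial_qB_q(Z^1,Z^1)$. Thus $|\partial_\theta\mu|\lesssim1$ and $|\partial_\eps\mu|\lesssim\eps^{-1/2}$. Take $W=Z^1$ in \eqref{Zprime} and substitute $Z=Z^0+\eps'Z^1$ on the right. The terms $\eps'v^1\cdot\partial_qB_q(Z^0,Z^1)$ cancel, and we get
\begin{equation}\label{normal}
\mu\eps''+\tfrac12\mu'\eps'=f-\tfrac12\eps'\,v^0\cdot\partial_q\mu=f+O(|\eps'|),
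\end{equation}
where
\begin{equation}\label{f}
f:=\tfrac12v^1\cdot\partial_qB_q(Z^0,Z^0)-v^0\cdot\partial_qB_q(Z^0,Z^1)-\int_\Sigma\varpi\,\nabla^\perp\Psi^0\cdot\nabla\Psi^1.
\end{equation}
As $v^1_\eps=1$ and $v^0_\eps=0$, we have $f=\frac12\partial_\eps B_q(Z^0,Z^0)+O(1)$.

Let $Y:=(0,y)$, so that $B_q(Y,Y)=I$ and $|Y|_*=r^{-2}$. Write $Z^0=Z^\flat+cY$ with $c=c(\Psi^0)$. By \eqref{point}, $|Z^\flat|_*\lesssim1$ and $|c|\lesssim\sqrt\eps$. In the expansion
\begin{equation}\label{expand}
\partial_\eps B_q(Z^0,Z^0)=c^2\partial_\eps I+2c\,\partial_\eps B_q(Z^\flat,Y)+\partial_\eps B_q(Z^\flat,Z^\flat),
\end{equation}
the last two terms are therefore bounded, by \eqref{B}. To find $c$, we take $W=Y$ in \eqref{var}:
\begin{equation}\label{flux}
cI=-\gamma-\int_\Sigma\varpi y\dd\sigma-B_q(Z^\flat,Y).
\end{equation}
By dominated convergence, $-B_q(Z^\flat,Y)$ tends to $\int_\Sigma(u\circ\Theta)\cdot\partial_s\Theta\dd\sigma$, computed at the resting state. This is the average over $y$ of the circulations along the curves $\Theta(\cdot,y)$. By Stokes' formula it equals $\oint_\Gamma u\cdot{\rm d}\xi+\int_\Sigma\varpi y$. Hence $cI\to-a$. Lemma~\ref{lem:chart} now gives $\sqrt\eps f\to-a^2\sqrt\kappa/(4\pi)$. Since $\eps'\to0$, the first assertion follows from \eqref{normal}.

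On a flight as in the second assertion, $-\eps''\asymp\eps^{-1/2}$. So $\eps$ is concave. If $N^2$ is its maximum, then $\eps'^2\asymp N-\sqrt\eps$. It follows that $N_0\asymp N$ and $\tau\asymp N^{3/2}$. Let $t<\tilde t$ be the two times at which the distance takes a given value $\eps<N^2$. We prove in Appendix~\ref{app:tech} that
\begin{equation}\label{twotimes}
|f(t)-f(\tilde t)|\lesssim\eps^{-1/2}\beta,\qquad\beta:=\tau(1+N\eps^{-1/4}).
\end{equation}
Multiplying \eqref{normal} by $\eps'$ and integrating over the flight, we obtain
$$|N_1-N_0|\lesssim\int_0^{N^2}\tau\big(\eps^{-1/2}+N\eps^{-3/4}\big)\dd\eps+\tau N\lesssim\tau N.\qedhere$$
\end{proof}

The second assertion excludes an accumulation of small elastic bounces, much as in Halpern's theorem on convex billiards \cite{Hal}.

\begin{proof}[Proof of Theorem~\ref{adh}]
By right continuity, Lemma~\ref{lem:suction} applies on some interval $[t_0,t_0+\delta]$. Suppose that a flight begins at $t_1\in[t_0,t_0+\delta[$. By concavity, $\eps'(t_1^+)>0$. Hence $t_1>t_0$, and (N) gives $\eps'(t_1^-)<0$. So $t_1$ ends another flight $]t_2,t_1[$, and $t_2>t_0$ for the same reason. We obtain in this way infinitely many flights $]t_{k+1},t_k[$ inside $]t_0,t_1[$.

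Let $n_k$ be the value of $\mu\eps'^2$ at $t_k^+$. Since $e\leqslant1$, Lemma~\ref{lem:suction} gives
$$n_k\leqslant\big(1+C(t_k-t_{k+1})\big)n_{k+1}.$$
The $n_k$ are thus bounded below, and so are the durations $t_k-t_{k+1}\asymp n_{k+1}^{3/2}$. This is impossible.

For $e=1$, time reversal preserves (K), (N) and resting contacts, and it changes $a$ into $-a$. This gives the second statement. Finally, the uniqueness proof of Theorem~\ref{main} uses (A) only on a short interval after each resting contact, so the consequences follow.
\end{proof}

\section{Back to the contact laws}\label{sec:back}

\begin{proof}[Proof of Theorem~\ref{select}]
At a contact, the solution of \eqref{var} does not depend on the circulation. We may therefore apply Propositions~\ref{prop:uniq} and~\ref{prop:exist} to the outgoing state at $t_1$, with any value $\gamma_+$. The velocity at $t_1^+$, and hence the energy, is the same for all $\gamma_+$. Proposition~\ref{prop:red} only requires the circulation to be constant on each flight, so each continuation is a weak solution.

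The repulsive force adds $-\delta^{-1}G'(\eps/\delta)$ to the right hand sides of \eqref{red3} and \eqref{normal}. This term is smooth away from contact, so the free case of Section~\ref{sec:local} is unaffected. The conserved energy is now $E+G(\eps/\delta)$. Consequently $\eps\gtrsim\delta$ and the solution is global. The bounds \eqref{equi} hold uniformly in $\delta$.

We argue as for assertion 3 of Theorem~\ref{main}. Near a real shock $t_1$ with speed $V$, the solution reaches $\eps=\delta$ at a time $t_\delta\to t_1$, and its state there tends to the incoming state. Set $\zeta(t):=\eps(t_\delta+\delta t)/\delta$. Since $|f|+|\mu'|\lesssim\eps^{-1/2}\lesssim\delta^{-1/2}$, equation \eqref{normal} becomes
$$\mu\zeta''=-G'(\zeta)+O(\sqrt\delta),\qquad\zeta(0)=1,\quad\zeta'(0)\to-V.$$
On bounded intervals of the new time, $\mu$ tends to a constant. The solution of the limit equation returns to $\zeta=1$ in finite time, with velocity $V$. So the solid leaves the layer $\{\eps<\delta\}$ after a time $O(\delta)$, with $\eps'=V+o(1)$. By \eqref{equi}, its state then tends to the outgoing state given by (N) with $e=1$. Proposition~\ref{prop:exist} carries the convergence into the next flight, and we conclude by induction.
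\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor}]
At a resting contact, \eqref{point} and linearity give $\|u\|_{L^\infty}\lesssim\sqrt E+\|\omega\|_{L^\infty}$. Under (H), finitely many charts cover all contacts. Hence $|a-\gamma|\leqslant C_0(\sqrt E+\|\omega_0\|_{L^\infty})$. In the first case $a$ cannot vanish, and Theorem~\ref{adh} gives $T_r=+\infty$. Such data exist: if $v_0=0$ and $\omega_0=0$, then \eqref{var} and \eqref{hardy} give $E\lesssim\gamma^2\sqrt{\eps(q_0)}$.

In the second case, $2E=B_q(Z,Z)$ is a function of $(q,p)$ alone. By \eqref{var}, $\partial_pE=v$ and $\partial_qE=-\frac12\partial_qB_q(Z,Z)$. The system with repulsion is therefore Hamiltonian, and it preserves the measure $\nu={\rm d}q\,{\rm d}p=\det(\partial p/\partial v)\dd q\dd v$. The matrix $\partial p/\partial v$ is the sum of $M$ and the added mass matrix. So $\nu$ does not depend on the chart, and it is comparable to Lebesgue measure by \eqref{B}.

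Fix $R>0$ and let $\mathcal N$ be the set of data with $E<R$ and $T_r<R$. It is measurable, since the proof of Theorem~\ref{main} shows that $T_r$ is lower semicontinuous. For small $\alpha,d>0$, the open set
$$\mathcal V:=\{E<R,\ 0<\eps<d,\ |\eps'|<\alpha\}$$
has measure $O(d\alpha)$. Let $\tau_d$ be the time which a solution spends in $\mathcal V$ before $T_r$. The invariance of $\nu$, Theorem~\ref{select} and Fatou's lemma give $\int_{\mathcal N}\tau_d\dd\nu\leqslant R\,\nu(\mathcal V)$.

For data in $\mathcal N$ we have $\eps'\to0$ as $t\to T_r^-$. For all small $d$, the distance must then decrease from $d$ to $0$ at a speed less than $\alpha$, so that $\tau_d\geqslant d/\alpha$. Dividing by $d$ and using Fatou's lemma again, we get $\nu(\mathcal N)\lesssim\alpha^2$. Thus $\nu(\mathcal N)=0$.
\end{proof}

\appendix
\section{Construction of the area preserving coordinates}\label{app:chart}

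We prove Lemma~\ref{lem:chart}.

\medskip\noindent{\bf Step 1} (Straightening the wall).
Near the contact point of $q_*$, let $x$ be the counterclockwise arclength of the orthogonal projection on the wall. The part of $\overline{\Omega(q_*)}$ outside a small neck $\{|x|<\delta_0\}$ is a closed disk with four corners. It is diffeomorphic to a rectangle, by a map which we may prescribe near the two sides $|x|=\delta_0$. Hence $x$ extends to a circle valued function without critical points on a neighborhood of $\overline{\Omega(q_*)}$. Each of its level curves crosses $\partial\C$ and $\Gamma(q_*)$ once, transversally.

Let $z$ be the time along the flow of $\nabla^\perp x$, counted from the wall. The coordinates $(x,z)$ have Jacobian $1$. In the neck, $z$ equals the distance to the wall to first order.

For $q$ near $q_*$, the curve $\Gamma(q)$ is a smooth graph over $x$, whose height has a nondegenerate minimum depending smoothly on $q$. We translate $x$ so that this minimum is at $x=0$, and denote by $\Xi(q,x,z)$ the point with coordinates $(x,z)$. The signed distance to the wall also has a nondegenerate minimum on $\Gamma(q)$. This minimum is a smooth extension of $\eps$, and a normal translation shows that its differential is not zero. It can thus serve as a coordinate. We have $\Omega(q)=\{0<z<H(q,x)\}$, with $H$ smooth and
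$$H=\eps+\kappa(\theta)x^2+O(\eps^2+\eps x^2+|x|^3),\qquad\partial_xH(q,0)=0.$$
Define
$$r:=\sqrt H,\qquad s:=\int_0^xH(q,x')\dd x',\qquad y:=z/H,\qquad\Theta_q(s,y):=\Xi(q,x,yH).$$
The Jacobian of $\Theta_q$ is $1$. As $r\asymp\sqrt\eps+|x|$ and $|s|\asymp|x|r^2$, we get \eqref{weight}.

\medskip\noindent{\bf Step 2} (Orders).
Below, subscripts on $H$, $s$ and $\Xi$ denote partial derivatives in the variables $(q,x,z)$. Say that a function of $(q,x,y)$ has $x$-order $k$ if it is $O(r^k)$ and remains so under repeated application of $r^2\partial_\eps$, $r\partial_x$, $\partial_\theta$ and $\partial_y$. Smooth functions have $x$-order $0$. The functions $r^k$, $s_\theta$ and $s_\eps$ have $x$-orders $k$, $3$ and $1$; the last two are periodic in $x$ because the area is constant. Since
$$\partial_s=H^{-1}\partial_x,\qquad\partial_q|_s=\partial_q|_x-(s_q/H)\partial_x,$$
a function of $x$-order $k$ has order $k$. With the smooth vector $F:=\Xi_x+yH_x\Xi_z$, we have
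\begin{equation}\label{dTheta}
\partial_s\Theta=F/H,\qquad\partial_y\Theta=H\Xi_z,\qquad\partial_q\Theta=\Xi_q+yH_q\Xi_z-(s_q/H)F.
\end{equation}
This proves assertion 1.

\medskip\noindent{\bf Step 3} (Laplacians).
In the coordinates $(x,z)$, the Laplacian has smooth coefficients. The coefficient $2\nabla x\cdot\nabla z$ of $\partial_x\partial_z$ vanishes on the wall in the neck, so it has $x$-order $2$. Consequently, if $g(q,x)$ has $x$-order $k$, then $\Delta(zg)$ has order $k$, while $\nabla^2(zg)=O(r^{k-1})$. Taking $g=1/H$, we see that $\Delta y$ has order $-2$. In the same way,
$$\Delta\big(y(1-y)r^k\big)=\Delta\big(zr^{k-2}-z^2r^{k-4}\big)=-2|\nabla z|^2r^{k-4}+O(r^{k-3}).$$
This proves assertion 3.

Formula \eqref{dTheta} can be written as
$$w_j=\Xi_{q_j}\circ\Xi^{-1}+\nabla^\perp(z\,s_{q_j}/H).$$
The first term is smooth. The function $s_{q_j}/H$ has $x$-order $1$ for the $\theta$ directions and $-1$ for the $\eps$ direction. The bounds of assertion 2 follow. For the $\theta$ directions the second term is $O(r)$, which gives the continuity. The pair $(e_j,w_j)$ is admissible for $\eps>0$, because $\Theta_q$ preserves area and maps boundary to boundary. For $\eps=0$ we pass to the limit in $L^2$.

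\medskip\noindent{\bf Step 4} (Integrals).
We have ${\rm d}\sigma=H\dd x\dd y$. By \eqref{dTheta}, $H\partial_\theta\Theta\cdot\partial_s\Theta=O(1)$. Both $s_\eps$ and $H_x$ are nonzero multiples of $x$ up to $O(x^2)$, and $|F|^2$ is a function of $q$ up to $O(r)$. Hence
$$H\partial_\eps\Theta\cdot\partial_s\Theta=-s_\eps|F|^2/H+O(1)=C(q)H_x/H+O(1).$$
The integral of $H_x/H$ over the circle is zero, which gives the first bound of assertion 4. Finally $I=\iint|F|^2H^{-1}\dd x\dd y$, with $|F|=H_\eps=1$ at $\eps=x=0$. The substitution $x=\sqrt\eps\,x'$ and dominated convergence give the two limits. \qed

\section{Proofs of the technical estimates}\label{app:tech}

Let $\eps>0$, $Y=(0,y)$ and $W=(\eta,\Phi)\in\mathcal H_q$ with $c(\Phi)=0$. An integration by parts in $\Omega(q)$ gives
$$B_q(W,Y)=-\eta\cdot\int_\Sigma\partial_q\Theta\cdot\partial_s\Theta\dd\sigma-\int_\Sigma\Phi\,\Delta y\dd\sigma.$$
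We estimate this expression and its $\eps$ derivative by Lemma~\ref{lem:chart}, \eqref{weight} and \eqref{hardy}. This yields
\begin{equation}\label{orth}
|B_q(W,Y)|\lesssim\|W\|,\qquad\text{and}\quad|\partial_\eps B_q(W,Y)|\lesssim\eps^{-1/2}\|W\|\ \text{ if }\eta_\eps=0.
\end{equation}

\begin{proof}[Proof of Lemma~\ref{lem:ell}]
By \eqref{hardy} and \eqref{B}, $\|Z\|\lesssim1$ and $\|Z-cY\|\lesssim1$. For $\eps>0$, take $W=Y$ in \eqref{var} and apply \eqref{orth} to $Z-cY$. We get $|c|I\lesssim1$, that is, $|c|\lesssim\sqrt\eps$.

The function $\psi:=(\Psi-cy)\circ\Theta^{-1}$ is bounded in $H^1_0(\Omega(q))$ and, by Lemma~\ref{lem:chart},
$$\Delta\psi=\omega-\textstyle\sum_jv_j\curl w_j-c\,\Delta y=O(K).$$
Let $b:=y(1-y)r^4K$, and choose $r_0$ so that $-\Delta b\asymp K$ where $r<r_0$. On $\{r\geqslant r_0\}$, local elliptic estimates bound $\psi$ in $C^1$, so $|\psi|\lesssim b$ there. The weak maximum principle extends this inequality to $\{r<r_0\}$.

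Near a point where $r^2\asymp h$, use the variables $(s/h^2,y)$. On boxes of a fixed size in these variables, $r$ varies by a bounded factor. The Jacobian matrix of $\Theta/h$ has determinant $1$, and it is bounded together with its derivatives. Hence $\hat\Psi:=(\Psi-cy)/h^2$ solves a uniformly elliptic equation with uniformly smooth coefficients. The right hand side and $\hat\Psi$ itself are $O(K)$, and $\hat\Psi$ vanishes on $\{y=0,1\}$. The classical local estimates give, in the scaled variables,
\begin{equation}\label{box}
|\nabla\hat\Psi|\lesssim K,\qquad\|\hat\Psi\|_{H^2({\rm box})}\lesssim K,
\end{equation}
and $\nabla\hat\Psi$ has modulus of continuity $CK\lambda$. For distant points this modulus follows from the first bound. Scaling back gives \eqref{point}. It also gives \eqref{LL}, since $h\lambda(d/h)\lesssim\lambda(d)$.

Take now a convergent sequence of data. By the bounds just proved, a subsequence of $(v_n,c_n)$ converges, and $\Psi_n$ converges in $C^1$, locally where the limit weight is positive. The limit satisfies \eqref{point} with $K=1/r$, so it belongs to $\mathcal H_q$. Since $|U_{q_n}(Z_n)|\lesssim|s|^{-1/3}$, these fields converge in $L^2(\Sigma)$. We can pass to the limit in \eqref{var}, using test functions supported away from $\{s=0\}$ if the limit is a contact. The limit is thus the unique solution of \eqref{var}. Finally, $u_n$ converges almost everywhere and its $L^2$ norm converges, so it converges in $L^2(\C)$.
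\end{proof}

\begin{proof}[Proof of \eqref{twotimes}]
Here $[\,\cdot\,]$ denotes the difference between the times $t$ and $\tilde t$. Weights and norms are taken at time $t$. We have $[\eps]=0$ and $|[\theta]|+|[p_\theta]|\lesssim\tau\leqslant\beta$.

At intermediate times the distance lies between $\eps$ and $N^2$. So \eqref{point} gives $|\partial_s\Psi|\lesssim1/r$ and $|\partial_y\Psi|\lesssim N+r^3$ at these times, whence $\|\Psi\|\lesssim1+N\eps^{-1/4}$. By \eqref{dual},
\begin{equation}\label{dvort}
\Big|\int_\Sigma[\varpi]\Phi\Big|\lesssim\beta\|\Phi\|\quad\text{for }\Phi\in H^1(\Sigma),\qquad\Big|\int_\Sigma[\varpi]y\Big|\lesssim\tau.
\end{equation}
Subtract the variational problems for $Z^0$, and those for $Z^1$. The differences lie in $\{\eta_\eps=0\}$, and only $\theta$ varies in $B_q$. We get $\|[Z^0]\|+\|[Z^1]\|\lesssim\beta$, and then $\|[Z^\flat]\|\lesssim\beta$ by \eqref{hardy}.

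Next subtract the two identities \eqref{flux}. We have $|[I]|\lesssim\tau\eps^{-1/2}$ and $\partial_\theta B_q(Z^\flat,Y)=O(1)$. Together with \eqref{orth} and \eqref{dvort}, this gives
$$|[c]|\lesssim\eps^{1/2}\beta.$$

We now vary the arguments of \eqref{expand} one at a time.
\begin{itemize}
\item The change of $\theta$ costs $O(\tau\eps^{-1/2})$, by \eqref{B}.
\item The change of $c$ costs $O\big(|[c]|(\eps^{1/2}\eps^{-3/2}+\eps^{-1/2})\big)=O(\eps^{-1/2}\beta)$.
\item The change of $Z^\flat$ costs $O(\beta)$ in the second term, by \eqref{orth}. It costs $O(\|r^{-2}\|_{L^2}\beta)=O(\eps^{-1/4}\beta)$ in the third.
\end{itemize}
The terms of \eqref{f} which contain $\partial_\theta B_q$ vary by $O(\beta)$.

There remains $\int_\Sigma\varpi J$, where $J:=\nabla^\perp\Psi^0\cdot\nabla\Psi^1$. The inequality in \eqref{dual} gives $\|[J]\|_{L^1}\lesssim\beta$. For $\Psi^0$ and $\Psi^1$, \eqref{box} shows that $\partial_s\Psi^i=O(1/r)$ and $\partial_y\Psi^i=O(\sqrt\eps+r^3)$. It also shows that their scaled gradients obey the same bounds in quadratic mean on each box. Since $|J|_*$ is comparable to $r^{-2}$ times the scaled gradient of $J$,
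$$\|J\|\lesssim\|\sqrt\eps\,r^{-3}+1\|_{L^2}\lesssim\eps^{-1/4}.$$
By \eqref{dvort}, this last term varies by $O(\eps^{-1/4}\beta)$, and \eqref{twotimes} follows.
\end{proof}

\end{document}
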